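\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\db}{\bar\partial}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\title{Symplectic surgeries and monodromy substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every symplectic rational blowdown along the configuration $C_2$ is a lantern substitution in a Lefschetz pencil. More generally, every surgery on a closed symplectic $4$-manifold which exchanges two Stein fillings is a monodromy substitution. A Stein domain embeds, up to deformation, in an integral symplectic $4$-manifold if and only if its word of vanishing cycles occurs in the monodromy of Donaldson's pencils. These results follow from an extension theorem valid in all dimensions: Donaldson's pencils can be isotoped to agree with any holomorphic Morse function on a Stein subdomain.
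\end{abstract}

\section{Introduction}

The theorems of Donaldson \cite{Do} and Gompf \cite{Go} encode closed symplectic $4$-manifolds by positive words in Dehn twists. Endo and Gurtas \cite{EG} showed that applying a lantern relation to such a word performs the rational blowdown of Fintushel and Stern \cite{FS} along $C_2$, and they suggested matching other relations with other surgeries. Endo, Mark and Van Horn-Morris \cite{EMV} found relations for $C_p$ and for several further families. Gay and Mark \cite{GM} constructed the corresponding fibrations on convex neighborhoods of symplectic configurations. These results do not show that a surgery given geometrically can be seen in a monodromy, because the fibration on the piece to be removed has no evident reason to extend to a pencil on the closed manifold.

In this paper we prove that it always extends. Any exchange of Stein fillings in a closed symplectic $4$-manifold is therefore a monodromy substitution, and the relation may be any one that describes the two fillings. In particular the converse of the theorem of Endo and Gurtas holds. The pencil can be taken to be Donaldson's, and we obtain a characterization of the Stein subdomains of an integral symplectic $4$-manifold by subwords of its monodromy.

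The closest earlier result is due to Auroux, Mu\~noz and Presas \cite{AMP}, who adapt Donaldson's pencils to a Morse function on a Lagrangian submanifold while keeping uniform transversality estimates. Our method is to give up those estimates on the Stein domain. We first make Donaldson's sections exactly holomorphic there, a device used in \cite{Do0} and by Giroux and Pardon \cite{GP}. We then add a holomorphic term which is exponentially large inside the domain and exponentially small near its boundary. Where this term is not small, Bertini's theorem replaces the estimates.

Section 2 contains the definitions. We prove the extension theorem in Section 3 and the main theorems on $4$-manifolds in Section 4. Rational blowdowns are treated in Section 5 and Luttinger surgery in Section 6.

\section{Lefschetz pencils and substitutions}

Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n$.

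\begin{defn}\label{pencil}
A pair $s=(s_0,s_1)$ of sections of a complex line bundle over $X$ is a {\it Lefschetz pencil} if the following hold:

(i) $s$ is transverse to zero, and the {\it base locus} $B=s^{-1}(0)$ is symplectic;

(ii) the map $F=s_1/s_0:X-B\to\CP^1$ has finitely many critical points, and near each of them $F=\text{const}+z_1^2+\cdots+z_n^2$ in complex coordinates whose complex structure is tamed by $\omega$ at that point;

(iii) away from the critical points, each {\it fiber} $\{t_0s_0+t_1s_1=0\}$ is a symplectic submanifold, positively oriented by $\omega$.
\end{defn}

An {\it isotopy} is a smooth family of pencils. A small isotopy makes the critical values distinct. In the rest of this section $n=2$. Removing small disks about the base points from a regular fiber, we obtain a surface $\Sigma_g^m$ with $m$ boundary components. The {\it monodromy} of the pencil is the word formed by the vanishing cycles in $\Sigma_g^m$. Its class modulo elementary transformations and simultaneous conjugations is an isotopy invariant.

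Let $\Sigma$ be a compact connected oriented surface with non-empty boundary. A positive word $P=c_1\cdots c_r$ in simple closed curves on $\Sigma$ is {\it allowable} if every $c_i$ is non-zero in $H_1(\Sigma)$. We write $P\equiv Q$ if the corresponding products of right-handed Dehn twists agree in the mapping class group of $\Sigma$ relative to the boundary.

\begin{defn}\label{contain}
A pencil {\it contains} $P$ if there is an orientation-preserving embedding $\Sigma\subset{\rm int}\,\Sigma_g^m$ such that the monodromy is equivalent to a word $P\cdot R$ and every component of $\Sigma_g^m-\Sigma$ meets $\partial\Sigma_g^m$. If $P\equiv Q$, we say that $Q\cdot R$ is obtained from $P\cdot R$ by a {\it substitution}.
\end{defn}

Let $\pi:N_P\to D$ be the Lefschetz fibration over the disk with fiber $\Sigma$ and allowable word $P$. It comes with complex charts at the critical points and with a trivialization $A\times D$ near the horizontal boundary, where $A$ is a collar of $\partial\Sigma$. We recall its symplectic structure (cf.\ \cite{Go}, \cite{GP}, \cite{LVW}).

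\begin{defn}
A $1$-form $\lambda$ on $N_P$ is {\it fiberwise Liouville} if

(i) $d\lambda$ is positive on the fibers and tames the complex structure at the critical points;

(ii) near the horizontal boundary, $\lambda$ is pulled back from a form on $A$ which is positive on $\partial\Sigma$.

\noindent
Let $\sigma$ be a $1$-form on $D$ with $d\sigma>0$ and $\sigma|_{\partial D}>0$. The form $\lambda+K\pi^*\sigma$ is {\it adapted} if, for every $K'\geq K$, the form $d(\lambda+K'\pi^*\sigma)$ is symplectic and its Liouville field points outward along both faces of $N_P$.
\end{defn}

Fiberwise Liouville forms exist with any admissible germ along $\partial\Sigma$. Indeed, every irreducible component of every fiber has boundary, so Stokes' theorem gives no obstruction on a single fiber, and one patches by a partition of unity on $D$. By Thurston's argument, $\lambda+K\pi^*\sigma$ is adapted for large $K$, locally uniformly in $(\lambda,\sigma)$. The pairs $(\lambda,\sigma)$ form a convex set, so any two adapted forms are joined by a path of adapted forms. We round corners without further mention. Every Stein domain of complex dimension two is deformation equivalent to some $N_P$ (\cite{LP}, \cite{AO}, \cite{GP}).

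A compact domain $W\subset X$ is {\it convex} if $\omega$ has a primitive near $\partial W$ whose Liouville field points outward. A {\it deformation} of $W$ is a family of symplectic forms $\omega_t$ on $W$ with such primitives $\lambda_t$, $0\le t\le 1$. It is a {\it Liouville deformation} if the $\lambda_t$ are primitives on all of $W$. The next lemma is standard.

\begin{lem}\label{implant}
Given a deformation of a convex domain $W\subset X$ starting at $\omega|_W$, there is a family of symplectic forms on $X$, starting at $\omega$, which equal $\omega$ outside a neighborhood of $W$ and positive constant multiples of $\omega_t$ on $W$. Outside $W$ the family depends only on the $\lambda_t$ near $\partial W$. For a Liouville deformation it is an isotopy.
\end{lem}

\noindent{\it Proof}. Extend the $\lambda_t$ over a thin exterior collar $\partial W\times[0,1]$, with coordinate $r$, so that $d\lambda_0=\omega$, $(d\lambda_t)^2>0$ and $dr\wedge\lambda_t\wedge d\lambda_t>0$. Let $\rho(r)$ be non-increasing, equal to $1$ near $0$ and to $0$ near $1$. Put $\tau=t\rho(r)$ and $\vartheta_t=e^{-C\tau}\lambda_\tau$. Then
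\[
(d\vartheta_t)^2=e^{-2C\tau}\bigl((d\lambda_\tau)^2+2t|\rho'|\,dr\wedge(C\lambda_\tau-\dot\lambda_\tau)\wedge d\lambda_\tau\bigr),
\]
where $\lambda_\tau$ is differentiated with $\tau$ fixed. This is positive for large $C$. Use $e^{-Ct}\omega_t$ on $W$, $d\vartheta_t$ on the collar and $\omega$ elsewhere. The last assertion follows from Moser's theorem. $\square$

\medskip

Suppose that $P\equiv Q$ are allowable. The relation identifies neighborhoods of $\partial N_P$ and $\partial N_Q$ fiber by fiber. Every fiberwise Liouville form $\lambda$ on $N_P$ agrees near the boundary with such a form $\lambda'$ on $N_Q$: take one with the same germ along $\partial\Sigma$ and interpolate by a cut-off function on $D$.

Let $W\subset X$ be a convex domain with a deformation to $N_P$. By Lemma \ref{implant} we may deform $\omega$ so that it equals $d(\lambda+K\pi^*\sigma)$ on $W=N_P$, where both $\lambda+K\pi^*\sigma$ and $\lambda'+K\pi^*\sigma$ are adapted. Then
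\[
X'=(X-{\rm int}\,N_P)\cup N_Q
\]
is symplectic. We say that $X'$ is obtained by a {\it $(P,Q)$-surgery}. This is the usual gluing of fillings along a contact boundary. The pairs $(\lambda,\lambda')$ form a convex set, so Lemma \ref{implant}, applied to $X$ and $X'$ together, shows that the deformation class of $X'$ does not depend on $\lambda,\lambda',\sigma,K$.

\section{Pencils via holomorphic functions}

In this section $n$ is arbitrary and $X$ is {\it integral}: we are given a Hermitian line bundle $L$ with a connection of curvature $-i\omega$. Choose a compatible almost complex structure $J$, with metric $g$. Norms and radii refer to $g_k=kg$ unless otherwise stated.

A sequence $s$ of pairs of sections of $L^k$ is {\it asymptotically holomorphic} if $|\nabla^js|=O(1)$ and $|\nabla^j\db s|=O(k^{-1/2})$ for each $j$. It is a {\it Donaldson sequence} if in addition $s_0$, $s$ and $\partial(s_1/s_0)$ are uniformly transverse to zero. Put
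\[
\Theta(s)=s_0\,\partial s_1-s_1\,\partial s_0 .
\]
We use the following results of Donaldson \cite{Do} (see also \cite{Au1}).

\smallskip

(D1) Donaldson sequences exist for every $J$. An asymptotically holomorphic sequence at $C^3$-distance $o(1)$ from a Donaldson sequence is again one.

(D2) For a Donaldson sequence there are $\eta,\rho>0$ with the following properties for large $k$. Where $|s|\le\eta$, the derivative $\partial s$ has a right inverse of norm at most $1/\eta$. The balls of radius $2\rho$ about the zeros of $\Theta(s)$ in $X-B$ are disjoint. On the concentric balls $B_j$ of radius $\rho$, we have $|s|\geq\eta$, and $\nabla\Theta(s)$ has an inverse of norm at most $1/\eta$. Outside these balls $|\Theta(s)|\geq\eta|s|$.

(D3) A modification of $s$ in the balls $B_j$ gives a Lefschetz pencil. It can be omitted in a ball on which $J$ is integrable and $s$ is holomorphic. For large $k$ the isotopy class of the pencil is independent of $J$ and of the sequence.

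\smallskip

\noindent
We call this class the {\it Donaldson pencil of degree $k$}.

Let $U\subset X$ be an open set carrying a complex structure and a strictly plurisubharmonic function $\varphi$ with $\omega=dd^c\varphi=2i\partial\db\varphi$. Suppose that $\{\varphi\le c\}$ is compact, and let $Z$ be a compact subset of $\{\varphi<c\}$. We do not assume that $U$ is connected.

\begin{thm}\label{ext}
Let $f$ be a holomorphic function on $U$ with non-degenerate critical points. For every sufficiently large $k$ such that $L^k|_U$ is topologically trivial, the Donaldson pencil of degree $k$ is isotopic to a pencil which equals $(e,fe)$ near $Z$. In particular $F=f$ near $Z$. Here $e$ is a nowhere vanishing holomorphic section with
\[
\log|e|=-k\varphi+h_k+\text{\rm const},
\]
where $h_k$ is bounded in $C^1$, for the metric $g$, independently of $k$.
\end{thm}

\noindent{\it Proof}. Choose regular values $c_0<c_1<\cdots<c_6<c$ of $\varphi$ such that $Z\subset U_0$, where $U_i=\{\varphi<c_i\}$. Each $U_i$ is Stein. Choose $J$ to be the given complex structure near $\overline U_6$. Then $L$ is holomorphic there. Let $s$ be a Donaldson sequence.

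\smallskip

{\it Step 1: we make $s$ holomorphic on $U_4$.} Let $u$ be the solution of $\db u=\db s$ on $U_6$ of least $L^2$-norm. We claim that $u$ and each of its derivatives are $O(k^{-1/2})$ on $\overline U_5$. We follow the weighted argument of Berndtsson \cite{Be} and Delin \cite{De}.

Embed $X$ smoothly in a Euclidean space. For $x\in\overline U_5$ put
\[
\psi(y)=-\delta\,(1+k|y-x|^2)^{1/2}.
\]
Then $|\nabla\psi|$ and $|\nabla^2\psi|$ are at most $C\delta$, and $\int e^\psi$ is bounded independently of $k$ and $x$. For small fixed $\delta$ and large $k$, the curvature of $L^k\otimes K_{U_6}^{-1}$ with the additional weight $e^{-\psi}$ is at least $k\omega/2$. The section $ue^\psi$ is orthogonal to the holomorphic sections in $L^2(e^{-\psi})$. H\"ormander's estimate \cite{Dem} therefore gives
\[
\int_{U_6}|u|^2e^\psi\le C'\int_{U_6}|\db s+u\,\db\psi|^2e^\psi ,
\]
with $C'$ independent of $\delta$, $k$ and $x$. For small $\delta$ the term containing $u$ on the right is absorbed, and we get $\int|u|^2e^\psi=O(1/k)$. Elliptic estimates on the unit ball about $x$ prove the claim.

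Replace $s$ by $s-\chi_0u$, where $\chi_0$ is a fixed cut-off function supported in $U_5$ and equal to $1$ on $U_4$. By (D1) this is a Donaldson sequence, and it is holomorphic on $U_4$. We make the modification (D3) only in the balls not contained in $U_4$. For large $k$ they miss $\overline U_3$. From now on $s$ denotes the resulting pencil.

\smallskip

{\it Step 2: the section $e$.} The trivial bundle with $|1|=e^{-k\varphi}$ has the same curvature as $L^k$. On $U_6$ the two differ by a flat unitary bundle, which is topologically trivial by hypothesis. Its holonomy is thus $\exp(i\sum a_j\alpha_j)$, where the $\alpha_j$ form a basis of $H^1(U_6;\mathbb Z)$ and $0\le a_j<2\pi$.

Since $U_6$ is Stein, there are closed holomorphic $1$-forms $\theta_j$ representing $i\alpha_j$. The product of a multivalued flat section with $\exp(-\sum a_j\int\theta_j)$ is single-valued and holomorphic, and the functions ${\rm Re}\int\theta_j$ are single-valued. After multiplying by a constant we obtain a holomorphic section $e$ of $L^k$ on $U_6$ with
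\begin{equation}\label{size}
|e|=\exp\bigl(-k(\varphi-c_1)+h_k\bigr),
\end{equation}
where the $h_k$ stay in a bounded subset of a fixed finite-dimensional space of pluriharmonic functions.

\smallskip

{\it Step 3: a family of pairs.} Choose a finite-dimensional space $V$ of holomorphic functions on $U_6$ which contains $1$ and $f$ and generates the $2$-jets at each point of $\overline U_3$. Fix an open ball $\mathcal B\subset V\oplus V$ containing $(0,0)$ and $(1,f)$.

Take a cut-off function supported in $U_3$ and equal to $1$ near $\overline U_2$. Alter it in the doubles of the balls $B_j$ so that it becomes constant on each $B_j$. For large $k$ the resulting function $\chi$ is supported in $U_3$, equals $1$ near $\overline U_2$, and has bounded derivatives. Put
\[
s^p=s+\chi\,p\,e\qquad(p\in\mathcal B).
\]

We check that every $s^p$ satisfies Definition \ref{pencil} on $X-U_2$. Outside $U_3$ nothing has changed. On $\overline U_3-U_2$, the difference $s^p-s$ is exponentially small in $C^2$ by \eqref{size}, uniformly in $p$. On the balls $B_j$ meeting this set, $s^p$ is holomorphic. By (D2) it has no zeros there in $\overline U_3-U_2$, and its critical points in that set are non-degenerate. At the other points of $\overline U_3-U_2$ we have
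\[
|\Theta(s^p)|\geq\eta'|s^p|,\qquad |s_0^p\,\db s_1^p-s_1^p\,\db s_0^p|\le o(1)\,|s^p|
\]
for a fixed $\eta'>0$. The first inequality follows from the uniform surjectivity of $\partial s^p$ where $|s|\le\eta$, and from (D2) elsewhere. Hence $|\db F|<|\partial F|$ off the base locus, so the fibers are smooth and symplectic. Along the base locus $\nabla s^p$ is uniformly surjective and almost complex linear, which gives (i) and (iii) there.

\smallskip

{\it Step 4: Bertini's theorem.} Near $\overline U_2$ the pair $s^p=s+pe$ is holomorphic. It satisfies Definition \ref{pencil} at a point unless one of two things happens there:
\begin{itemize}
\item it vanishes and its derivative has rank less than $2$;
\item it does not vanish and $F$ has a degenerate critical point.
\end{itemize}
Each condition has complex codimension $n+1$ in the space of $2$-jets. At each point, the map sending $p$ to the $2$-jet of $s+pe$ is affine and surjective. Thus the parameters $p$ which fail at some point of $\overline U_2$ form a closed subset of $\mathcal B$, contained in countably many smooth images of manifolds of real dimension at most $\dim_{\mathbb R}\mathcal B-2$. Its complement is dense and path-connected, and it contains $p=0$. Consequently $s$ is isotopic to a pencil $s^p$ with $|p-(1,f)|<1/k$.

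\smallskip

{\it Step 5: equality near $Z$.} By \eqref{size}, $s/e$ is exponentially small on a fixed neighborhood of $\overline U_0$. Hence $s^p/e=(1,f)+h$, where $h$ is holomorphic and tends to zero on $\overline U_0$ with all derivatives in the fixed metric $g$. Choose a cut-off function $\chi_1$ supported in $U_0$, equal to $1$ near $Z$, and locally constant near the finitely many critical points of $f$ in $\overline U_0$. On $U_0$ consider
\[
\bigl((1,f)+(1-t\chi_1)h\bigr)e\qquad(0\le t\le1).
\]
The first component does not vanish. The ratio of the components is $C^2$-close to $f$ and is holomorphic near the critical points of $f$. For large $k$ this is therefore an isotopy of pencils, and it ends at a pencil equal to $(e,fe)$ near $Z$. $\square$

\section{Stein domains and subwords}

From now on $X$ has dimension four. Let $P$ be an allowable word, and let $d$ be the order of the torsion subgroup of $H_1(N_P;\mathbb Z)$.

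\begin{thm}\label{embed}
If $X$ is integral, the following conditions are equivalent.

{\rm (a)} $X$ contains a domain which has a Liouville deformation to $N_P$.

{\rm (b)} The Donaldson pencil of degree $k$ contains $P$ for every sufficiently large multiple $k$ of $d$.

{\rm (c)} Some Lefschetz pencil formed by sections of a positive power of $L$ contains $P$.
\end{thm}

\begin{thm}\label{main}
Let $P\equiv Q$ be allowable words, and let $X'$ be obtained from a closed symplectic $4$-manifold $X$ by a $(P,Q)$-surgery. After deformations of their symplectic forms, $X$ and $X'$ admit Lefschetz pencils with monodromies $P\cdot R$ and $Q\cdot R$ respectively, for one and the same word $R$. The first is a Donaldson pencil. The two pencils agree outside the pieces $N_P$ and $N_Q$, and they restrict to the given fibrations on these pieces.
\end{thm}

To apply Theorem \ref{ext} we need a holomorphic model of $N_P$.

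\begin{lem}\label{model}
There are a complex surface with holomorphic functions $z,w$, a smooth function $\psi\geq|w|^2$ on it, and numbers $\delta,T_0>0$ with the following properties. For $1\le r\le1+\delta$ and $T\geq T_0$, put $N(r,T)=\{|z|\le r,\ |w|\le T\}$.

{\rm (i)} The map $z:N(r,T)\to\{|z|\le r\}$ is a Lefschetz fibration isomorphic to $N_P$, with all critical points in the interior of $N(1,T_0)$.

{\rm (ii)} On a neighborhood of $\{|w|\geq T_0\}$, the surface is the product of the $z$-disk and a union of annuli, and $\psi=|w|^2$.

{\rm (iii)} On $N(r,T)$, the function $\psi+|z|^2$ is strictly plurisubharmonic and $d^c\psi$ is fiberwise Liouville.
\end{lem}

\noindent{\it Proof}. An allowable Lefschetz fibration over the disk is a simple branched covering of a bidisk, followed by the projection to the first factor, and the branch set is a positive braided surface. This is proved in \cite{LP} when $\partial\Sigma$ is connected and by Zuddas \cite{Zu} in general. By Rudolph \cite{Ru}, a positive braided surface is isotopic through braided surfaces to the part of a smooth algebraic curve lying over a topological disk in the $z$-plane.

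Uniformize this disk and shrink it slightly. We obtain a holomorphic covering $(z,w)$ of $\{|z|<1+2\delta\}\times\mathbb C$, simply branched along a smooth curve on which $w$ is bounded. For large $T_0$ this gives (i) and the product structure in (ii).

Let $v=\sum\chi_j|v_j|^2$. Here the $v_j$ are local defining functions of the ramification curve, and the $\chi_j$ are non-negative cut-off functions supported in $\{|w|<T_0-1\}$ whose sum is positive on that curve. The form $dd^c(|z|^2+|w|^2)$ is semi-positive. It degenerates only on the kernel of $d(z,w)$ along the ramification curve. This kernel is transverse to the curve, so $dd^cv$ is positive on it. Hence $\psi=|w|^2+\varepsilon v$ has $\psi+|z|^2$ strictly plurisubharmonic on $\{|z|\le1+\delta\}$ for small $\varepsilon>0$. Since $dd^c|z|^2$ vanishes on the fibers and at the critical points, $d^c\psi$ is fiberwise Liouville. $\square$

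\medskip

We also record a consequence of Stokes' theorem. Let $s$ be a pencil of sections of $L^k$. On $\{s_0\neq0\}$ write $\nabla\hat s_0=-i\beta\otimes\hat s_0$, where $\hat s_0=s_0/|s_0|$. Then $d\beta=k\omega$. If $G$ is a compact region in a fiber other than $\{s_0=0\}$ and $\partial G$ misses $B$, then
\begin{equation}\label{stokes}
k\int_G\omega=\int_{\partial G}\beta+2\pi\,\#(G\cap B).
\end{equation}

\noindent{\it Proof of Theorem \ref{main}}. Put $N=N(1,T_0)$. Choose a fiberwise Liouville form $\lambda'$ on $N_Q$ which agrees with $d^c\psi$ near $\partial N_Q=\partial N$. Put
\[
\varphi=\psi+K|z|^2,\qquad N^+=N(1+\delta,T),\qquad N_Q^+=(N^+-N)\cup N_Q ,
\]
and extend $\lambda'$ over $N_Q^+$ by $d^c\psi$.

For large $K$, the forms $d^c\varphi$ on $N^+$ and $\lambda'+Kd^c|z|^2$ on $N_Q^+$ are adapted. By Lemma \ref{model}(ii), how large $K$ must be does not depend on $T$. We have
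\[
\varphi\le K+\max_N\psi\quad\text{on }N,\qquad \varphi\geq\min\{K(1+\delta)^2,T^2\}\quad\text{on }\partial N^+.
\]
Taking first $K$ and then $T$ large, we find $c$ such that $N\subset\{\varphi<c\}$ and $\{\varphi\le c\}$ is compact in ${\rm int}\,N^+$.

By Section 2 we may deform the symplectic forms so that $X\supset N^+$ and $X'\supset N_Q^+$ carry a common constant multiple of these two structures. The form $\omega$ is exact near $N^+$, so its class lifts to $H^2(X,N^+;\mathbb R)$. Adding a small closed form supported outside $N^+$ and rescaling, we make $X$ integral. This deforms $X'$ at the same time. We absorb the constant factors into $\varphi$.

The class $c_1(L)|_{N^+}$ is torsion, so it is killed by $d$. Apply Theorem \ref{ext} with $U={\rm int}\,N^+$, $Z=N$, $f=z$, and $k$ a large multiple of $d$. We obtain a representative of the Donaldson pencil which equals $(e,ze)$ near $N$.

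Extend the line bundle to $X'$ using the trivialization $e$, and replace the pair by $(1,\pi)$ on $N_Q$. The symplectic form on $N_Q$ is adapted, so this is a Lefschetz pencil on $X'$.

It remains to read off the monodromies. Let $D=\{|z|\le1\}$. After a small isotopy away from $N$, the other critical values are distinct and avoid $\partial D$ and the critical values of $N$ and $N_Q$. Remove a neighborhood of the base points. Over $D$, the first pencil is then the union of $N$ and a Lefschetz fibration whose fiber is the closure of $\Sigma_g^m-\Sigma$, glued along $\partial\Sigma\times D$. The second pencil is the union of $N_Q$ and the same fibration. Let $R_1$ be the word of this common part. Its curves are disjoint from $\Sigma$, so elementary transformations move them past the curves of $P$ and $Q$ without changing anything. The monodromies over $D$ are thus $P\cdot R_1$ and $Q\cdot R_1$. Over the complementary disk the pencils coincide and give a word $R_2$. Take $R=R_1\cdot R_2$. $\square$

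\medskip

\noindent{\it Proof of Theorem \ref{embed}}. (a)$\Rightarrow$(b). We repeat the preceding proof with $Q=P$. The deformation is now Liouville, so by Lemma \ref{implant} it changes $\omega$ only by an isotopy, and $X$ is already integral. Thus the Donaldson pencil has monodromy $P\cdot R$ for every large multiple $k$ of $d$.

Let $G$ be the closure of a component of the complement of $\Sigma$ in a regular fiber over $D$. Near $N$ we have $s_0=e$, so $\beta=d^c(k\varphi-h_k)$. For large $k$ its integral over each component of $\partial\Sigma$ is positive. Hence $\int_{\partial G}\beta<0$. Since $G$ has positive area, \eqref{stokes} shows that $G$ contains a base point, as Definition \ref{contain} requires.

(b)$\Rightarrow$(c) is clear.

(c)$\Rightarrow$(a). This is a relative form of Gompf's construction \cite{Go}. Let $D\subset\CP^1$ be a disk neighborhood of the vanishing paths for $P$, containing no other critical values. We may assume that $\infty$ is a regular value outside $D$. The subsurface $\Sigma$ sweeps out a copy of $N_P\subset X-B$ on which $F=\pi$. Fix a fiberwise Liouville form $\lambda$ on a slight enlargement of $N_P$.

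We first find a $1$-form $\gamma$ on $X$ with three properties: it vanishes near $B$; it equals $\varepsilon\lambda-\beta$ on $N_P$; and $k\omega+d\gamma$ is positive on the fibers and tames the complex structures at the critical points. Consider a fiber over a point of $D$, and a component $G$ of the complement of $N_P$ in it. By \eqref{stokes}, the prescribed values of $\gamma$ force $G$ to have area
\[
2\pi\,\#(G\cap B)+\varepsilon\int_{\partial G}\lambda .
\]
This is positive for small $\varepsilon$, because $G$ contains a base point. So $\gamma$ exists on this fiber, and hence on nearby fibers. Over $\CP^1-D$ we may use $\gamma=0$. Patch these forms by a partition of unity pulled back from $\CP^1$. The three properties are preserved, since the differentials of the patching functions vanish on the fibers and at the critical points.

There is an $\omega$-tame almost complex structure $J$ for which $F$ is holomorphic and which is standard in the charts at the base points and critical points \cite{Go}. Let $\omega_{FS}$ be the Fubini--Study form of area $2\pi$. Near a base point, $F^*\omega_{FS}$ is $dd^c\log|s|$ in these coordinates. In a small ball on which $\gamma=0$, replace $\log|s|$ by a convex non-decreasing function of it which is constant near the base point. This gives a smooth closed $J$-semi-positive form $\Omega$ in the class $k[\omega]$.

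The form $(1-t)\Omega+tk\omega$ tames $J$ for $0<t\le1$. For small $t>0$, so does
\[
(1-t)\Omega+t(k\omega+\tau\,d\gamma)\qquad(0\le\tau\le1).
\]
Indeed, on the small balls $\gamma=0$. Elsewhere the second term tames $J$ on $\ker dF$, the first is positive on vectors outside $\ker dF$, and compactness applies. All these forms are cohomologous, hence isotopic to $k\omega$. For $\tau=1$, the restriction to $N_P$ is $d(t\varepsilon\lambda+(1-t)\pi^*\sigma)$, where $\sigma$ is a primitive of $\omega_{FS}|_D$ positive on $\partial D$. This primitive is adapted for small $t$, which proves (a). $\square$

\medskip

Theorem \ref{main} starts from a relation. No generality is lost by doing so.

\begin{cor}\label{stein}
Let $W\subset X$ be a convex domain which is deformation equivalent to a Stein domain. Let $X'$ be obtained by replacing $W$ with any Stein filling $W'$ of its contact boundary, glued by any contactomorphism. After deformations of their symplectic forms, $X$ and $X'$ admit Lefschetz pencils whose monodromies differ by a single substitution which realizes this surgery.
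\end{cor}

\noindent{\it Proof}. Both $W$ and $W'$ are deformation equivalent to allowable Lefschetz fibrations \cite{GP}. These induce two open books supporting the same contact structure. By Giroux's theorem (\cite{Gi}; see \cite{BHH}, \cite{LV} for proofs), the open books have a common positive stabilization up to contact isotopy. A positive stabilization is induced by adding a $1$-handle to the fiber and a vanishing cycle which runs over it once. This preserves allowability and the deformation class of the filling. Hence the surgery is a $(P,Q)$-surgery for some $P\equiv Q$, and Theorem \ref{main} applies. $\square$

\begin{rem}
Since $U$ may be disconnected in Theorem \ref{ext}, finitely many surgeries along disjoint domains are realized in one pencil. One adds constants to the functions $f$ on the components so that their images are disjoint.
\end{rem}

\section{Examples}

We begin with the converse of the theorem of Endo and Gurtas. A symplectic sphere of square $-4$ has a convex neighborhood $C_2$. Its symplectic rational blowdown \cite{Sy} replaces $C_2$ by the rational ball $B_2$, which is the disk cotangent bundle of $\mathbb{RP}^2$.

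\begin{thm}\label{lantern}
Let $X'$ be the symplectic rational blowdown of a closed symplectic $4$-manifold $X$ along a symplectic sphere of square $-4$. After deformations of their symplectic forms, $X$ and $X'$ admit Lefschetz pencils with monodromies
\[
d_1d_2d_3d_4\cdot R\qquad\text{and}\qquad abc\cdot R,
\]
where $d_1d_2d_3d_4\equiv abc$ is a lantern relation. The sub-fibrations defined by the two sides of the relation are the given $C_2$ and $B_2$ up to isotopy.
\end{thm}

\noindent{\it Proof}. Let $\Sigma$ be a sphere with four holes, and let $d_1,\dots,d_4$ be its boundary-parallel curves. The contact boundary of $C_2$ is supported by the open book with page $\Sigma$ and monodromy $t_{d_1}t_{d_2}t_{d_3}t_{d_4}$ \cite{GM}. By Wendl's theorem \cite{We}, a minimal strong filling of a contact manifold with a given planar open book is deformation equivalent to an allowable Lefschetz fibration which induces that open book. Applied to $C_2$ and $B_2$, this gives words $P\equiv Q\equiv d_1d_2d_3d_4$. Their lengths are $4$ and $3$, because the Euler characteristics of $C_2$ and $B_2$ are $2$ and $1$.

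Cap off all but two of the holes. The resulting mapping class group is $\mathbb Z$, and we see that each of the six pairs of holes is separated by exactly two curves of $P$, and by exactly two curves of $Q$. A boundary-parallel curve separates three pairs, and any other essential curve separates four. It follows that $P$ consists of $d_1,\dots,d_4$, once each, and that $Q=abc$ has no boundary-parallel curve. Then $t_at_b=t_{d_1}t_{d_2}t_{d_3}t_{d_4}t_c^{-1}$ is a multitwist. By Margalit's characterization \cite{Ma}, this is a lantern relation. Now apply Theorem \ref{main}. $\square$

\medskip

Blowing up the base points gives two Lefschetz fibrations over $S^2$ related by an $L$-substitution in the sense of \cite{EG}.

\begin{exmp}
Consider symplectic spheres which meet $\omega$-orthogonally in one of the configurations $C_p$, $C_{p,q}$, $\mathcal W_{p,q,r}$ or $\mathcal N_{p,q,r}$. By Gay and Mark \cite{GM}, they have a convex neighborhood carrying a symplectic Lefschetz fibration. Its word $P$ is one side of a relation $P\equiv Q$ of \cite{EMV}, and $N_Q$ is a rational ball. The neighborhood is deformation equivalent to $N_P$, since a Lefschetz fibration determines the strong filling it supports up to deformation \cite{LVW}. By Theorem \ref{main}, the rational blowdown of any such configuration in any closed symplectic $4$-manifold is realized by that relation.

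For instance, J.~Park's exotic $\CP^2\#7\overline{\CP}{}^2$ \cite{Pa} is a symplectic rational blowdown of $\CP^2\#13\overline{\CP}{}^2$ along $C_7$. It therefore arises from a pencil on this rational surface by a single daisy substitution.
\end{exmp}

\begin{exmp}
The proof of Theorem \ref{lantern} shows that $B_2$ is deformation equivalent to $N_{abc}$. The deformation is Liouville because $H^2(B_2,\partial B_2;\mathbb R)=0$. Also $H_1(B_2;\mathbb Z)=\mathbb Z/2$. Theorem \ref{embed} and Lemma \ref{implant} now give the following criterion. An integral symplectic $4$-manifold contains a Lagrangian $\mathbb{RP}^2$ if and only if its Donaldson pencils of large even degree contain the side $abc$ of a lantern relation.
\end{exmp}

\section{Other surgeries}

Theorem \ref{ext} also applies to surgeries which are not exchanges of fillings. A {\it partial conjugation} changes a monodromy $R_1\cdot R_2$ by applying a power of a twist $t_\gamma$ to all curves of $R_2$, where the product of the twists in $R_2$ preserves $\gamma$. It is known to be a Luttinger surgery (see \cite{Au2}). The converse below is close in spirit to \cite{AMP}.

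\begin{thm}
Let $X'$ be obtained from an integral symplectic $4$-manifold $X$ by a Luttinger surgery. For every sufficiently large $k$, the manifold $X'$ has a Lefschetz pencil whose monodromy is a partial conjugation of that of the Donaldson pencil of degree $k$ on $X$.
\end{thm}

\noindent{\it Proof}. Near the Lagrangian torus take coordinates $x_1,x_2\in\mathbb R/2\pi\mathbb Z$ and $y_1,y_2$, with $\omega=\sum dy_j\wedge dx_j$, such that the surgery curve $\gamma$ is the $x_1$-circle. Declare $y_j+ix_j$ to be holomorphic. Then $\omega=dd^c\varphi$ for $\varphi=|y|^2/2$. The bundle $L$ is topologically trivial there, since $\omega$ is exact and $H^2(T^2;\mathbb Z)$ has no torsion. By Theorem \ref{ext} we may assume that $F=\exp(y_2+ix_2)$ on $\{|y_1|,|y_2|\le r\}$ for some small $r$.

Following \cite{ADK}, the surgery removes $\{|y_1|,|y_2|\le r/2\}$ and reglues $\{|y_1|,|y_2|\le r\}$. The gluing map is
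\[
(x_1,x_2,y_1,y_2)\longmapsto(x_1+\ell\chi(y_1),x_2,y_1,y_2)
\]
where $y_2\geq r/2$, and it is the identity elsewhere. Here $\ell\in\mathbb Z$, and $\chi$ increases from $0$ to $2\pi$ on $[-r/3,r/3]$. This map is symplectic and preserves $F$. So $F$ descends to a Lefschetz pencil on $X'$.

Cut along the preimage of a circle $|F|={\rm const}$, close to $|F|=1$ and free of critical values. The two halves of $X'$ are identified with those of $X$, on one side by the displayed map and on the other by the identity. Along the cut these identifications differ by $t_\gamma^{\pm\ell}$ in each fiber. This is a partial conjugation. $\square$

\medskip

Each surgery in the following table is thus realized by the operation beside it.

\bigskip

\begin{center}
\begin{tabular}{|c||c|c|} \hline
surgery & piece removed & operation on the monodromy \\ \hline
rational blowdown & $C_2$ & lantern substitution \\ \hline
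rational blowup & $B_2$ & inverse lantern substitution \\ \hline
rational blowdown & $C_p$ & daisy substitution \\ \hline
exchange of Stein fillings & $N_P$ & substitution of $Q$ for $P$ \\ \hline
Luttinger surgery & $D^*T^2$ & partial conjugation \\ \hline
\end{tabular}
\end{center}

\bigskip

Our argument gives no bound on the degree $k$. It also identifies only the first of the two pencils in Theorem \ref{main} with Donaldson's.

\begin{prob}
Is the pencil on $X'$ in Theorem \ref{main} isotopic to a Donaldson pencil when $k$ is large?
\end{prob}

\end{document}
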